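\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\bc}{\mathbf c}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\pa}{\partial}

\title[Higher APS index theorem without rapid decay]{The higher Atiyah-Patodi-Singer index theorem\\ on Galois coverings without rapid decay}
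\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J20. Secondary: 58J22, 58J28, 19K56.}
\keywords{Galois coverings, group cocycles, index classes, higher eta invariants, twisted group algebras, Novikov conjecture.}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an arbitrary finitely generated group. We prove a higher Atiyah-Patodi-Singer formula on Galois $\Gamma$-coverings with $L^2$-invertible boundary operator, for products of cocycles of subexponential growth and degree at most three, with at most one factor of degree three. The formula holds in every degree for spin manifolds whose boundary has positive scalar curvature, and also for groups with subexponential decay. The boundary term is a classical eta integral, formed with a trace on a nilpotent extension of the group algebra. As a consequence, the Novikov conjecture holds for all bounded classes of degree three.
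\end{abstract}

\maketitle

\section{Introduction}

The higher index theorem of Connes and Moscovici \cite{CM} computes the pairing of a group cocycle $c$ with the index class of an elliptic operator on a Galois $\Gamma$-covering. Its geometric applications require that this pairing be defined on $K_0(C^*_r\Gamma)$. Connes and Moscovici proved that it is, when $\Gamma$ has the rapid decay property (RD) and $c$ grows polynomially. On a manifold with boundary the same issue arises already in the statement of the theorem, because the index class is obtained by inverting the boundary operator. Following work of Lott \cite{Lott}, a higher Atiyah-Patodi-Singer formula was established by Leichtnam and Piazza \cite{LP}; see also Wahl \cite{Wahl}. Gorokhovsky, Moriyoshi and Piazza \cite{GMP} obtained it with an explicit boundary term, assuming (RD), polynomial growth of $c$, and $L^2$-invertibility of the boundary operator. Later work replaces (RD) by a largeness condition. Chen, Wang, Xie and Yu \cite{CWXY} ask that the spectral gap be large compared with the exponential growth rates of $\Gamma$ and of the cocycle. Wang, Xie and Yu \cite{WXY} impose a similar lower bound on the scalar curvature of the boundary. (These two papers also treat delocalised cocycles, which we do not consider.)

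In this article we prove the formula
\[
\Ind_{(\bc,\Gamma)}(\D)=\int_{M_0}\AS\wedge\omega_{\bc}-\frac12\,\eta_{(\bc,\Gamma)}(\D_\pa)
\]
for cocycles of subexponential growth, with no condition on the size of the gap, in each of the following cases:
\begin{enumerate}
\item[(I)] $\Gamma$ is \emph{any} finitely generated group, and $\bc$ is a product of cocycles of degree at most three, of which at most one has degree three;
\item[(II)] the degree is arbitrary, and $\Gamma$ has subexponential decay, a weakening of (RD);
\item[(III)] the degree is arbitrary, $\Gamma$ is \emph{any} finitely generated group, and the Weitzenb\"ock term of the boundary operator is positive, as it is for a spin boundary of positive scalar curvature.
\end{enumerate}
Case (II) contains the theorem of \cite{GMP}. Case (I) applies, for example, to all powers of the bounded Maslov class of $\mathrm{Sp}(2g,\ZZ)$, a group without (RD) for $g\ge2$.

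In cases (I) and (II) the higher index depends only on the index class in $K_0(C^*_r\Gamma)$. For this reason (I) says something new about closed manifolds as well. The Novikov conjecture is known for the ring generated by classes of degree at most two \cite{CGM,Mathai,HaS}. The corresponding injectivity statement for the \emph{reduced} assembly map holds for finitely presented exact groups \cite{ABES}, but fails in general, already in degree two \cite{OAI}. We show that it holds for every group when the classes have subexponential growth, and that one factor of degree three may then be added. We know of no earlier result of this kind in degree three for arbitrary groups.

The proof does not extend a cyclic cocycle to a subalgebra of $C^*_r\Gamma$. Instead we encode the cocycle in a \emph{trace} on a nilpotent extension $\E$ of $\CC\Gamma$, and we complete $\E$ to a Banach algebra which lies \emph{over} $C^*_r\Gamma$ and has the same K-theory. The higher index then becomes an ordinary index with coefficients in a bundle of nilpotent curvature. Several ingredients come from earlier work. The description of cyclic cocycles by traces on nilpotent extensions is part of the theory of Cuntz and Quillen \cite{CQ}. Twisting by a primitive of a $2$-cocycle goes back to Gromov \cite{Gromov}, and was used for eta invariants by Azzali and Wahl \cite{AW}. The step from degree two to degree three uses derivations into a dual bimodule, as in Connes' $1$-traces \cite{Connes}. On closed manifolds, heat kernel estimates were used to convert positive scalar curvature into $\ell^1$-decay by Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ}.

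The statement one would most like to have is (II) with no hypothesis on $\Gamma$. We neither prove nor disprove it; it would imply the Novikov conjecture for all bounded classes. The growth hypothesis, by contrast, cannot be removed from (I).

After the preliminaries of Section \ref{sect:prelim}, we construct the algebra $\E$ and its trace in Section \ref{sect:algebra}. Section \ref{sect:continuity}, the core of the paper, constructs the completions. Index classes and higher indices are defined in Sections \ref{sect:index} and \ref{sect:higher}, where we also compare them with those of \cite{GMP}. Section \ref{sect:theorem} contains the main result, Theorem \ref{theo:main}, and its consequences.

\section{Preliminaries}\label{sect:prelim}

\subsection{Manifolds with cylindrical ends and Dirac operators}
Let $M_0$ be a compact oriented Riemannian manifold of even dimension, with possibly empty boundary $N$. Let $E=E^+\oplus E^-$ be a Hermitian Clifford module with a unitary Clifford connection. All structures are of product type near $N$, and we extend them to $M=M_0\cup((-\infty,0]\times N)$. If $s$ is the coordinate along the end, the Dirac operator $D$ takes there the form
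\[
D^\pm=\pm\pa_s+D_\pa .
\]
The \emph{Weitzenb\"ock term} of $D_\pa$ is the endomorphism $\mathcal R=D_\pa^2-\nabla^*\nabla$. We normalise the Atiyah-Singer form as in \cite[Theorem 4.1]{BGV}:
\[
\AS=(2\pi i)^{-\dim M/2}\widehat A(M)\ch(E/S).
\]
Twisting by a line bundle of curvature $F$ multiplies $\AS$ by $e^{-F}$.

Let $\Gamma$ be a group with identity $e$, finite symmetric generating set $\Sigma$ and word length $|\cdot|$. Let $\widetilde M\to M$ be a Galois $\Gamma$-covering. Lifts are denoted by a tilde. Choose $h_0\in C_c^\infty(\widetilde M_0;\RR)$, independent of $s$ near the boundary, whose translates $h_g(x)=h_0(g^{-1}x)$ sum to $1$. Extending it constantly along the end we obtain a map
\[
h=\sum_g h_g\,g\colon\widetilde M\to\CC\Gamma,\qquad h(gx)=gh(x).
\]

\subsection{Group cocycles}
Let $I\subset\CC\Gamma$ be the augmentation ideal. For $y\in\CC\Gamma$ of augmentation $1$ put $[y]=y-e\in I$. The elements $[g]$, $g\ne e$, form a basis of $I$, and
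\[
g[y]=[gy]-[g].
\]
Cocycles $c\colon\Gamma^{k+1}\to\CC$ are always homogeneous and alternating, and we extend them multilinearly. By the cocycle identity, if $v_1,\dots,v_k\in I$ then $c(g,v_1,\dots,v_k)$ does not depend on $g\in\Gamma$. We therefore regard $c$ as a $\Gamma$-invariant alternating $k$-form on $I$. The form
\[
\omega_c=c(dh,\dots,dh)=\sum c([g_1],\dots,[g_k])\,dh_{g_1}\wedge\dots\wedge dh_{g_k}
\]
descends to $M$ and represents the pull-back of the class of $c$. It is the form used in \cite{GMP}.

A \emph{gauge} is a concave nondecreasing function $\phi\colon[0,\infty)\to[0,\infty)$ with $\phi(0)=0$ and $\phi(n)=o(n)$. Gauges are subadditive, and sums of gauges are gauges. A sequence grows subexponentially if and only if it is $O(e^{\phi(n)})$ for some gauge, as one sees by taking a concave majorant of its logarithm. Thus $c$ has \emph{subexponential growth} when there is a gauge $\phi$ such that
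\begin{equation}\label{growth}
|c([g_1],\dots,[g_k])|\le C\,w(g_1)\cdots w(g_k),\qquad w(g)=e^{\phi(|g|)} .
\end{equation}
The group $\Gamma$ has \emph{subexponential decay} (SD) if there is a subexponential sequence $C_n$ with $\|f\|_{C^*_r\Gamma}\le C_n\|f\|_{\ell^2}$ for all $f$ supported in the ball of radius $n$. Property (RD) is the case of a polynomial $C_n$.

\begin{definition}\label{def:low}
A list $\bc=(c_1,\dots,c_m)$ of cocycles is \emph{of low degree} if either all the $c_i$ have degree $2$, or $c_1$ has degree $3$, $c_2$ has degree $1$ and the others have degree $2$. We put $\omega_\bc=\omega_{c_1}\wedge\dots\wedge\omega_{c_m}$.
\end{definition}

Two $1$-cocycles $c,c'$ define the $2$-cocycle $\frac12(c(v)c'(v')-c(v')c'(v))$, of quadratic growth, whose form is $\omega_c\wedge\omega_{c'}$. Hence, up to sign, Definition \ref{def:low} covers all products of even total degree in case (I). From now on $\bc$ is either a list of low degree or a single cocycle of even degree. Its total degree is $2p\ge2$, and its members satisfy \eqref{growth} with a fixed $w$.

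\subsection{Spectral homomorphisms}
A \emph{completion} of an algebra is its Hausdorff completion for a submultiplicative seminorm. We norm square matrices by the largest row sum of the norms of the entries, and we write $\spr$ for the spectral radius.

A contractive unital homomorphism $B\to A$, $b\mapsto\bar b$, of Banach algebras is called \emph{spectral} if it has dense range and $\spr(b)=\spr(\bar b)$ for every square matrix $b$ over $B$. It need not be injective. For such a homomorphism, $b$ is invertible whenever $\bar b$ is. Indeed, if $\bar b'$ is close to $\bar b^{-1}$, then $1-bb'$ and $1-b'b$ have spectral radius less than $1$. The density theorem \cite[Th\'eor\`eme A.2.1]{Bost} states that a homomorphism with dense range and this last property induces an isomorphism in K-theory. So $K_0(B)\cong K_0(A)$.

Let $\M(B)$ be the Banach algebra of infinite matrices with $\sum\|b_{ij}\|<\infty$. Finite matrices are dense in it. Hence $K_0(\M(B))=K_0(B)$, compatibly with the pairing with any continuous trace on $B$.

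\begin{lemma}\label{lem:stable}
Let $B\to A$ be spectral and $K\in\M(B)$. If $\spr(\bar K)<1$, then $\spr(K)<1$.
\end{lemma}

\begin{proof}
Write $K=K_0+K_1$ with $K_0\in M_n(B)$ and $\|K_1\|<1$. Let $P_n$ be the unit of $M_n(B)$. For $|z|\le1$ put $L=(1-zK_1)^{-1}$. Then
\[
1-zK=(1-zK_1)(1-zLK_0P_n).
\]
This is invertible if and only if $P_n-zP_nLK_0$ is invertible in $M_n(B)$. The same criterion holds over $A$, where it is satisfied.
\end{proof}

\section{The twisted group algebra associated to a group cocycle}\label{sect:algebra}

\subsection{The algebra and its trace}
We associate to $\bc$ the following data:
\begin{itemize}
\item a commutative graded algebra $Z=Z_0\oplus\dots\oplus Z_p$ with $Z_0=\CC$, on which $\Gamma$ acts by graded automorphisms;
\item an equivariant alternating bilinear map $\beta\colon I\times I\to Z_1$;
\item an invariant functional $\lambda$ on $Z$, vanishing on $Z_j$ for $j<p$.
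\end{itemize}
They will satisfy
\begin{equation}\label{chern}
\lambda\bigl(e^{-\beta(dh,dh)}\bigr)=\omega_\bc,\qquad\text{where }\ \beta(dh,dh)=\sum\beta([g],[g'])\,dh_g\wedge dh_{g'} .
\end{equation}

(D1) For a single cocycle $c$ of degree $2p$, take $Z_j=\Lambda^{2j}I$ for $j\le p$, with products of higher degree set to zero, and
\[
\beta(v,v')=-v\wedge v',\qquad \lambda(v_1\wedge\dots\wedge v_{2p})=p!\,c(v_1,\dots,v_{2p}).
\]

(D2) For a pair $(c_1,c_2)$ of degrees $3$ and $1$, take $Z=(\CC\oplus\Lambda^2I)\otimes(\CC\oplus I)$. Here $\Lambda^2I$ and $I$ are placed in degree $1$ and have square zero. Put
\begin{gather*}
\beta(v,v')=-(v\wedge v')\otimes1+1\otimes\tfrac12\bigl(c_2(v)v'-c_2(v')v\bigr),\\
\lambda((v\wedge v')\otimes v'')=c_1(v,v',v'').
\end{gather*}

Formula \eqref{chern} is immediate for (D1). For (D2) it follows from
\[
e^{-\beta(dh,dh)}=(1+dh\wedge dh)\otimes(1+dh\wedge\omega_{c_2}).
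\]
For a list of low degree we take the tensor product of the data (D1) of its $2$-cocycles and of the data (D2), if present. The maps $\beta$ are added and the functionals $\lambda$ are multiplied, so \eqref{chern} persists.

\begin{definition}
The algebra $\E=\bigoplus_{g\in\Gamma}Zu_g$ has the product
\[
(zu_g)(z'u_{g'})=z\,g(z')\,e^{\beta([g],[gg'])}\,u_{gg'} .
\]
We put $\tau(\sum z_gu_g)=\lambda(z_e)$.
\end{definition}

Associativity follows from the identity
\begin{equation}\label{area}
\beta(v'-v,v''-v)=\beta(v,v')+\beta(v',v'')-\beta(v,v''),
\end{equation}
applied to $[g],[gg'],[gg'g'']$. We have $u_gu_{g^{-1}}=1$ and $\tau(zu_gz'u_{g^{-1}})=\lambda(z\,g(z'))$. Since $\lambda$ is invariant, $\tau$ is a trace. Discarding the terms of positive degree gives a homomorphism $\E\to\CC\Gamma$, $a\mapsto\bar a$, with nilpotent kernel.

\subsection{The twisted Mishchenko bundle}
On $\widetilde M$ define
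\[
U_g(x)=e^{\beta([h(gx)],[g])}u_g,\qquad \alpha=\beta([h],dh).
\]
By \eqref{area}, applied to $[g],[h(gg'x)],[gg']$, we have $U_{gg'}(x)=U_g(g'x)U_{g'}(x)$. Moreover
\[
dU_g\,U_g^{-1}+g^*\alpha=\beta([gh]-[g],g\,dh)=U_g\alpha U_g^{-1}.
\]
Let $R$ be a Banach algebra with a unital homomorphism $\E\to R$. The functions $f\colon\widetilde M\to R$ with $f(gx)=U_g(x)f(x)$ are the sections of a smooth bundle $\V_R$ of free right $R$-modules of rank one over $M$. By the last formula, $d+\alpha$ is a connection on $\V_R$. It is of product type on the end, and its curvature is $\beta(dh,dh)$.

We write $\D_R$ and $\D_{R,\pa}$ for $D$ and $D_\pa$ twisted by $\V_R$. Throughout, $A$ denotes $C^*_r\Gamma$ or $\ell^1\Gamma$. For $R=A$ the connection is flat and $\V_A$ is the usual Mishchenko bundle.

\section{Continuity properties of the trace}\label{sect:continuity}

A completion $B$ of $\E$ is \emph{spectral over $A$} if $a\mapsto\bar a$ extends to a spectral homomorphism $B\to A$. This section is devoted to the following result.

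\begin{proposition}\label{prop:extension}
There is a completion $B$ of $\E$, spectral over $A$, on which $\tau$ is continuous, in each of the following cases:
\begin{enumerate}
\item[(I)] $\bc$ is of low degree and $A=C^*_r\Gamma$;
\item[(II)] $\bc$ is a single cocycle, $\Gamma$ has {\rm(SD)} and $A=C^*_r\Gamma$;
\item[(III)] $\bc$ is a single cocycle and $A=\ell^1\Gamma$.
\end{enumerate}
\end{proposition}

We need three lemmas. For a gauge $\psi$, let $A_\psi$ be the completion of $\CC\Gamma$ for the submultiplicative norm
\[
\|f\|_\psi=\inf\sum_ne^{\psi(n)}\|f_n\|_A .
\]
The infimum is over finite decompositions $f=\sum f_n$ with $f_n$ supported in the ball of radius $n$. The first lemma uses a change of weights familiar from \cite{GL}.

\begin{lemma}\label{lem:weights}
The homomorphism $A_\psi\to A$ is spectral.
\end{lemma}

\begin{proof}
For $r>0$ the function $\psi_r(n)=\psi(n+r)-\psi(r)$ is a gauge, and $\psi-\psi(r)\le\psi_r\le\psi$. So $\|\cdot\|_{\psi_r}$ is an equivalent algebra norm on $A_\psi$. By concavity, $\psi_r(n)\le n\psi(r)/r$, which tends to $0$ as $r\to\infty$.

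Let $b$ be a matrix over $A_\psi$. Write $b=b'+b''$, where the entries of $b'$ are supported in a ball of radius $n$ and $\|b''\|_\psi<\epsilon$. Then
\[
\spr(b)\le\|b\|_{\psi_r}\le e^{\psi_r(n)}(\|\bar b\|+\epsilon)+\epsilon .
\]
Letting $r\to\infty$ and then $\epsilon\to0$ gives $\spr(b)\le\|\bar b\|$. Apply this to the powers of $b$. The inequality $\spr(\bar b)\le\spr(b)$ is automatic.
\end{proof}

\begin{lemma}\label{lem:triangular}
Let $q\colon\E\to B_0$ be a unital homomorphism with dense range in a Banach algebra. Let $\pi$ be a representation of $\E$ by bounded triangular matrices on a finite direct sum $\mathcal H$ of Banach spaces. Suppose that each diagonal entry of $\pi$ is the composition of $q$ with a continuous representation of $B_0$. If $B$ is the completion of $\E$ for $\max(\|q(a)\|,\|\pi(a)\|)$, then $B\to B_0$ is spectral.
\end{lemma}

\begin{proof}
The algebra $B$ is a closed subalgebra of $B_0\oplus\mathcal L(\mathcal H)$, so $\spr(b)=\max(\spr q(b),\spr\pi(b))$ for a matrix $b$ over $B$. By continuity, $\pi(b)$ is triangular and its diagonal entries are images of $q(b)$ under continuous homomorphisms. Hence $\spr\pi(b)\le\spr q(b)$.
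\end{proof}

Suppose now that $(Z,\beta)$ is a tensor product of data (D1); the functional $\lambda$ plays no role in the next lemma. The monomials in the $[g]$ form a basis of $Z$. We give $Z$ the weighted $\ell^1$-norm in which a monomial in $[g_1],\dots,[g_l]$ has norm $w(g_1)\cdots w(g_l)$. This norm is submultiplicative. Since $\gamma[g]=[\gamma g]-[\gamma]$, we have
\begin{equation}\label{bounds}
\|\gamma(z)\|\le(2w(\gamma))^{2j}\|z\|\quad(z\in Z_j),\qquad
\|\beta([\gamma],[\gamma g])\|\le C\,w(\gamma)^2w(g).
\end{equation}

\begin{lemma}\label{lem:key}
Let $\nu\colon Z\to X$ be a bounded graded unital homomorphism into a graded Banach algebra $X=X_0\oplus\dots\oplus X_p$. Assume that $A=\ell^1\Gamma$, or that $\Gamma$ has {\rm(SD)}, or that $\dim X<\infty$. Then $\E$ has a completion, spectral over $A$, on which the map $\sum z_gu_g\mapsto\nu(z_e)$ is continuous.
\end{lemma}

\begin{proof}
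Let $\mathcal H_j$ be the Banach space of functions $\xi\colon\Gamma\to X_j$ with $\sum_\gamma w(\gamma)^{-4j}\|\xi(\gamma)\|^2<\infty$. On $\mathcal H=\bigoplus_j\mathcal H_j$ put
\[
(\pi(zu_g)\xi)(\gamma)=\nu\bigl(\gamma(z)\,e^{\beta([\gamma],[\gamma g])}\bigr)\,\xi(\gamma g).
\]
Identity \eqref{area}, applied to $[\gamma],[\gamma g],[\gamma gg']$, shows that $\pi$ is multiplicative. Fix $z$ and $g$. By \eqref{bounds}, the part of $\pi(zu_g)$ which raises the degree by $i$ is a right translation followed by multiplication by a function of norm $O(w(\gamma)^{2i})$. It is therefore bounded from $\mathcal H_j$ to $\mathcal H_{j+i}$. Thus $\pi(a)$ is a bounded triangular matrix. Its diagonal entries are the operators $\rho(\bar a)$, where
\[
(\rho(f)\xi)(\gamma)=\sum_gf(g)\xi(\gamma g).
\]

We claim that there is a subexponential sequence $C_n'$ such that
\begin{equation}\label{diagonal}
\|\rho(f)\|_{\mathcal H_j}\le C_n'\|f\|_A\quad\text{for $f$ supported in the ball of radius $n$.}
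\end{equation}
Since $w(\gamma g)\le w(\gamma)w(g)$, the triangle inequality gives
\[
\|\rho(f)\|_{\mathcal H_j}\le e^{2j\phi(n)}\bigl\|\,|f|\,\bigr\|_{C^*_r\Gamma}.
\]
The last norm is at most $\|f\|_{\ell^1}$. Under (SD) it is at most $C_n\|f\|_{\ell^2}\le C_n\|f\|_{C^*_r\Gamma}$. This settles the first two cases.

If $\dim X<\infty$, it suffices to treat scalar functions. Let $P_k$ be the projection onto the sphere of radius $k$, and write
\[
\rho(f)=\sum_{|l|\le n}T_l,\qquad T_l=\sum_kP_k\,\rho(f)\,P_{k+l}.
\]
For fixed $l$ the summands have mutually orthogonal domains and mutually orthogonal ranges. On unweighted $\ell^2\Gamma$ each has norm at most $\|f\|_{C^*_r\Gamma}$. The weight is constant on spheres, so it multiplies each of these norms by at most $e^{2j\phi(n)}$. Hence \eqref{diagonal} holds with $C_n'=C(2n+1)e^{2p\phi(n)}$.

Choose a gauge $\psi$ with $C_n'=O(e^{\psi(n)})$. By \eqref{diagonal}, $\rho$ extends to a continuous representation of $A_\psi$ on each $\mathcal H_j$. Lemmas \ref{lem:weights} and \ref{lem:triangular} show that the completion of $\E$ for $\max(\|\bar a\|_\psi,\|\pi(a)\|)$ is spectral over $A$. Finally, let $\xi_e\in\mathcal H_0$ be the characteristic function of $e$. Then $\nu(z_e)=(\pi(a)\xi_e)(e)$, which is continuous in $a$.
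\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extension}]
In cases (II) and (III), let $X$ be the completion of $Z$. By \eqref{growth} the functional $\lambda$ is bounded, so Lemma \ref{lem:key} applies.

Suppose next that all members of $\bc$ have degree $2$. Each $c_i$ defines a bounded homomorphism from $\CC\oplus\Lambda^2I$ to the dual numbers $\CC\oplus\CC$. Let $\nu$ be the tensor product of these homomorphisms. Then $X$ is finite dimensional and $\lambda$ factors through $\nu$, so Lemma \ref{lem:key} applies again.

It remains to treat the lists in which $c_1,c_2$ have degrees $3,1$. Write $Z=Z'\oplus(Z'\otimes I)$, where $Z'$ is a tensor product of copies of $\CC\oplus\Lambda^2I$. Let $\E'$ be the algebra defined by $Z'$ and the $Z'$-component of $\beta$. As a vector space,
\[
\E=\E'\oplus\N,\qquad\N=\bigoplus_g(Z'\otimes I)u_g .
\]
Here $\N$ is an ideal of square zero with quotient $\E'$, hence an $\E'$-bimodule, and $\tau$ vanishes on the summand $\E'$. The formulas
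\[
\delta(zu_g)=c_2([g])\,zu_g,\qquad \mathbf d(zu_g)=(z\otimes[g])u_g
\]
define derivations $\delta\colon\E'\to\E'$ and $\mathbf d\colon\E'\to\N$. Since $\beta([g],[gg'])=\beta([g],g[g'])$, the product of $\E$ is
\begin{equation}\label{product}
(a,n)(a',n')=\bigl(aa',\ an'+na'+\tfrac12(\delta a\cdot\mathbf da'-\mathbf da\cdot\delta a')\bigr).
\end{equation}

Map the first tensor factor of $Z'$ to the square-zero extension $\CC\oplus\CC^\Sigma$ by
\[
v\wedge v'\mapsto(c_1(v,v',[\sigma]))_{\sigma\in\Sigma},
\]
and map the other factors to the dual numbers as before. This gives a bounded homomorphism $\nu$ from $Z'$ to a finite dimensional algebra. Lemma \ref{lem:key} provides a completion $B'$ of $\E'$, spectral over $C^*_r\Gamma$, on which the functionals
\[
a=\sum z_gu_g\ \longmapsto\ \tau([\sigma]\,a)=\lambda(z_e\otimes[\sigma]),\qquad\sigma\in\Sigma,
\]
are continuous.

The space $I$ is spanned by the elements $g[\sigma]=u_g[\sigma]u_g^{-1}$. Hence $\N$ is spanned by the elements $a_1[\sigma]a_2$ with $a_1,a_2\in\E'$. Since $\tau$ is a trace,
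\[
\tau(a_1[\sigma]a_2\,a)=\tau([\sigma]\,a_2aa_1).
\]
It follows that for \emph{every} $n\in\N$ the functional $\widehat n(a)=\tau(na)$ is continuous on $B'$. Give the Banach dual $B'^*$ the bimodule structure $(a_1Fa_2)(a)=F(a_2aa_1)$. Then $n\mapsto\widehat n$ is a map of $\E'$-bimodules.

Let $(a,n)$ act on $B'^*\oplus B'^*\oplus B'\oplus B'$ by left multiplication by
\[
\Pi(a,n)=\begin{pmatrix}
a&\frac12\delta a&-\frac12\widehat{\mathbf da}&\widehat n\\
0&a&0&\widehat{\mathbf da}\\
0&0&a&\delta a\\
0&0&0&a
\end{pmatrix}.
\]
Every entry is a bounded operator. The Leibniz rule and \eqref{product} show that $\Pi$ is a representation of $\E$. By Lemma \ref{lem:triangular}, the completion $B$ for $\max(\|a\|_{B'},\|\Pi(a,n)\|)$ is spectral over $B'$, and hence over $C^*_r\Gamma$. Finally $\tau(a,n)=\widehat n(1)$ is a matrix coefficient of $\Pi$, so $\tau$ is continuous on $B$.
\end{proof}

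From now on $B$ denotes a completion as in Proposition \ref{prop:extension}. If $B_1,B_2$ are two such completions, then so is the completion for the maximum of their seminorms, and it maps to both. Consequently the numbers defined below, which are all obtained by applying $\tau$ to constructions natural in $B$, do not depend on $B$.

\section{Index classes}\label{sect:index}

\subsection{Heat kernels}
Let $R$ be $A$ or $B$. On a closed manifold, the heat kernel is constructed in \cite[Chapter 2]{BGV} by correcting a formal solution with a Volterra series. The construction uses only that the norms on the coefficients are complete and submultiplicative, so it applies to $\D_R^2$ and to its transpose. It yields a unique smooth heat kernel $k_t$, natural in $R$. The associated semigroup commutes with $\D_R$ and is strongly continuous on smooth sections. As $t\downarrow0$, the kernel is $O(t^\infty)$ off the diagonal and has an asymptotic expansion with locally computed coefficients. These statements hold with all derivatives.

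For $R=B$, we write $\tr_\tau$ and $\str_\tau$ for the fibrewise trace and supertrace combined with $\tau$. We write $\Tr_\tau$ for the integral of $\tr_\tau$ over the diagonal.

\begin{lemma}\label{lem:local}
As $t\downarrow0$, the following hold uniformly on a closed manifold.
\begin{enumerate}
\item In even dimension, $\str_\tau k_t(x,x)\,d\mathrm{vol}$ converges to the top degree part of $\AS\wedge\omega_\bc$.
\item In odd dimension, $\tr_\tau(\D_Bk_t)(x,x)=O(t^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally the connection on $\V_B$ is $d+\sum z_i\alpha_i$, with finitely many real $1$-forms $\alpha_i$ and commuting elements $z_i\in Z_1$. The coefficients of the asymptotic expansion on the diagonal are polynomials in the $z_i$. The recursion which defines them is the same for any commuting values of the $z_i$.

For imaginary scalars $z_i$ we are twisting by a Hermitian line bundle. In even dimension, the local index theorem \cite[Theorem 4.1]{BGV} says that the singular terms of the supertrace vanish, and that the constant term is the top degree part of $\AS\wedge\exp(-\sum z_i\,d\alpha_i)$. In odd dimension, the theorem of Bismut and Freed \cite[Theorem 2.4]{BF} says that all terms of the trace of order lower than $t^{1/2}$ vanish. These are polynomial identities in the $z_i$, so they remain valid in $Z$. Now apply $\lambda$ and use \eqref{chern}.
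\end{proof}

By a partition of unity, $E\otimes\V_R$ is a direct summand of a trivial bundle $M\times R^l$. We choose the embedding naturally in $R$ and independent of $s$ on the end. Expanding in eigenfunctions of the scalar Laplacian, we then obtain a continuous homomorphism from the algebra of smooth kernels on $N$ into $\M(R)$.

\subsection{The spectral gap}
We say that $D_\pa$ \emph{has a gap over $R$} if the heat kernel $k_t$ of $\D_{R,\pa}^2$ tends uniformly to $0$ as $t\to\infty$. By the semigroup law, convergence along the integers is enough, and it implies exponential decay of $k_t$ and of all its derivatives.

\begin{proposition}\label{prop:gap}\leavevmode
\begin{enumerate}
\item If $\widetilde D_\pa$ is $L^2$-invertible, then $D_\pa$ has a gap over $C^*_r\Gamma$.
\item If $\mathcal R>0$, then $D_\pa$ has a gap over $\ell^1\Gamma$.
\item If $D_\pa$ has a gap over $A$, then it has a gap over $B$.
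\end{enumerate}
\end{proposition}

\begin{proof}
(1) The regular representation of $C^*_r\Gamma$ is faithful. So the heat operator on the Hilbert module of $L^2$-sections has the same norm as $e^{-t\widetilde D_\pa^2}$, which tends to $0$. Now use
\begin{equation}\label{sandwich}
k_{t+2}(x,x')=k_1(x,\cdot)\,e^{-t\D_{R,\pa}^2}\,k_1(\cdot,x').
\end{equation}

(2) Let $\mathcal R\ge\kappa>0$. Semigroup domination \cite{HSU,Gueneysu} states that the heat kernel $\widetilde k_t$ of $\widetilde D_\pa^2=\nabla^*\nabla+\mathcal R$ satisfies $|\widetilde k_t|\le e^{-\kappa t}\,\widetilde p_t$, where $\widetilde p_t$ is the scalar heat kernel of $\widetilde N$. The coefficients of the $\ell^1\Gamma$-valued heat kernel are the $\widetilde k_t(x,gx')$. Moreover
\[
\sum_g|\widetilde k_t(x,gx')|\le e^{-\kappa t}\sum_g\widetilde p_t(x,gx').
\]
The last sum is the scalar heat kernel of $N$, which is bounded for $t\ge1$.

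(3) Let $K\in\M(B)$ be the image of $k_1$. By hypothesis $\bar K^j\to0$, so $\spr(\bar K)<1$. Lemma \ref{lem:stable} gives $K^j\to0$ in $\M(B)$, and \eqref{sandwich} concludes the proof.
\end{proof}

\subsection{The index class}
Let $\J_R$ be the algebra of smooth kernels on $M\times M$, acting on sections of $E\otimes\V_R$, all of whose derivatives decrease faster than any power of $|s|+|s'|$. Schwartz sections are defined similarly. Let $\varrho$ be a smooth function on $M$ equal to $|s|$ far out on the end. Expansion in eigenfunctions of $\Delta+\varrho^2$ gives a homomorphism $\J_R\to\M(R)$, which preserves traces when $R=B$.

A \emph{parametrix} is an $R$-linear operator $Q$ such that $Q$ and its transpose act continuously on Schwartz sections, and such that $S_+=1-Q\D_R^+$ and $S_-=1-\D_R^+Q$ belong to $\J_R$. The Connes-Skandalis idempotent of $Q$ defines a class
\[
\Ind_R(\D)=\left[\begin{pmatrix}S_+^2&S_+(1+S_+)Q\\S_-\D_R^+&1-S_-^2\end{pmatrix}\right]-\left[\begin{pmatrix}0&0\\0&1\end{pmatrix}\right]\in K_0(R).
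\]
Two parametrices differ by $Q-Q'=S_+'Q-Q'S_-\in\J_R$. A linear homotopy then shows that the class does not depend on $Q$.

Assume that $D_\pa$ has a gap over $R$. We construct parametrices by gluing, as in \cite{APS}. Choose a partition of unity $\chi_1+\chi_2=1$ on $M$, and functions $\zeta_i$ equal to $1$ near the support of $\chi_i$. We require that $\chi_1,\zeta_1$ have compact support and equal $1$ on $M_0$, that $\chi_2,\zeta_2$ be supported in the open end, and that all four depend only on $s$ there. A prime on these functions denotes $\pa_s$.

Let $\widehat M$ be the double of a compact part of $M$ containing a neighbourhood of the support of $\zeta_1$. All the data extend to it, with the grading of $E$ reversed on the second half. Call $\widehat\D$ the resulting operator. For $T>0$ put
\[
\widehat Q_T=\int_0^T\widehat\D^-e^{-t\widehat\D^+\widehat\D^-}dt .
\]
On $\RR\times N$, consider the kernels
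\begin{equation}\label{cylinder}
G_t=(-\pa_s+\D_{R,\pa})\,\frac{e^{-(s-s')^2/4t}}{\sqrt{4\pi t}}\,e^{-t\D_{R,\pa}^2},\qquad G=\int_0^\infty G_t\,dt .
\end{equation}
Because of the gap, $G$ and its transpose act continuously on Schwartz sections, and $G$ inverts $\pa_s+\D_{R,\pa}$. Its kernel is smooth off the diagonal and decays exponentially in $|s-s'|$, with all derivatives.

The operator $Q_T=\zeta_1\widehat Q_T\chi_1+\zeta_2G\chi_2$ has the remainders
\begin{equation}\label{remainders}
\begin{aligned}
S_+&=\zeta_1e^{-T\widehat\D^-\widehat\D^+}\chi_1+(\zeta_1\widehat Q_T-\zeta_2G)\chi_1',\\
S_-&=\zeta_1e^{-T\widehat\D^+\widehat\D^-}\chi_1-\zeta_1'\widehat Q_T\chi_1-\zeta_2'G\chi_2 .
\end{aligned}
\end{equation}
The last two terms of $S_-$ vanish near the diagonal. Near the support of $\chi_1'$, the heat kernels of $\widehat M$ and of the cylinder have the same asymptotic expansion. There we therefore have
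\begin{equation}\label{locality}
\widehat Q_T-G=-\int_T^\infty G_t\,dt+\bigl(\text{a smooth kernel which is }O(T^\infty)\text{ as }T\downarrow0\bigr).
\end{equation}
Hence $S_\pm\in\J_R$, and $Q_T$ is a parametrix.

The construction is natural in $R$, so $\Ind_B(\D)$ maps to $\Ind_A(\D)$. For $A=C^*_r\Gamma$, the operator $Q_T$ inverts $\D_A^+$ modulo compact operators on the Sobolev Hilbert modules. Thus $\Ind_A(\D)$ is the usual index class, the one considered in \cite{GMP}. It vanishes when $\widetilde D$ is $L^2$-invertible. Its $\ell^1$-version has the analogous property.

\begin{proposition}\label{prop:vanishing}
If $D^2-\nabla^*\nabla\ge\kappa>0$ on all of $M$, then $\Ind_{\ell^1\Gamma}(\D)=0$.
\end{proposition}

\begin{proof}
Put $W_l=(C_l+\varrho^2)^l$, with $C_l\ge1$ so large that $|\Delta W_l|\le\frac\kappa2W_l$. By interior elliptic estimates, the Schwartz sections over $\ell^1\Gamma$ are the smooth sections $f$ of $\widetilde E$ such that $W_l\widetilde D^jf\in L^1(\widetilde M)$ for all $j,l$. The scalar heat semigroup satisfies $e^{-t\Delta}W_l\le e^{\kappa t/2}W_l$. By domination, $e^{-t\widetilde D^2}$ has norm at most $e^{-\kappa t/2}$ on $L^1$ with weight $W_l$. It also commutes with $\widetilde D$. Hence $\int_0^\infty\widetilde D^-e^{-t\widetilde D^+\widetilde D^-}dt$ and its transpose act continuously on Schwartz sections. This operator is a parametrix with $S_\pm=0$.
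\end{proof}

For closed spin manifolds this answers \cite[Question 1.1]{WXY}; compare \cite{MWXYZ}.

\section{Higher indices}\label{sect:higher}

\begin{definition}
In each case of Proposition \ref{prop:extension}, let $\Phi_\bc$ be the homomorphism
\[
K_0(A)\cong K_0(B)\xrightarrow{\ \tau\ }\CC .
\]
If $D_\pa$ has a gap over $A$, the \emph{higher index} is $\Ind_{(\bc,\Gamma)}(\D)=\Phi_\bc(\Ind_A(\D))$.
\end{definition}

By Proposition \ref{prop:gap}(3), the class $\Ind_B(\D)$ is defined. The higher index therefore equals $\Tr_\tau S_+^2-\Tr_\tau S_-^2$ for any parametrix over $B$. Integration by parts and the relation $\D^+_BS_+=S_-\D^+_B$ give
\[
\Tr_\tau(S_+-S_+^2)=\Tr_\tau(S_+Q\D_B^+)=\Tr_\tau(\D_B^+S_+Q)=\Tr_\tau(S_--S_-^2).
\]
Hence
\begin{equation}\label{calderon}
\Ind_{(\bc,\Gamma)}(\D)=\Tr_\tau S_+-\Tr_\tau S_- .
\end{equation}

We now compare this definition with that of \cite{GMP}. Let $t_c$ be the cyclic cocycle on $\CC\Gamma$ given by
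\[
t_c(g_0,\dots,g_{2p})=c(e,g_1,g_1g_2,\dots,g_1\cdots g_{2p})\quad\text{if }g_0\cdots g_{2p}=e,
\]
and by $0$ otherwise. Suppose that $\Gamma$ has (RD) and $c$ has polynomial growth. Then $t_c$ extends continuously to the Connes-Moscovici algebra $\mathcal B^\infty$, which has the K-theory of $C^*_r\Gamma$ \cite{CM}. By \cite[Section 4]{GMP}, the higher index of that paper is obtained by applying to the index class the homomorphism $[q]\mapsto(-1)^p\frac{(2p)!}{p!}\,t_c(q,\dots,q)$.

\begin{proposition}\label{prop:compatibility}
If $\Gamma$ has {\rm(RD)} and $c$ has polynomial growth, then $\Phi_c[q]=\frac{(2p)!}{p!}\,t_c(q,\dots,q)$ for every idempotent matrix $q$ over $\mathcal B^\infty$. Thus the two higher indices agree, up to the normalising sign $(-1)^p$.
\end{proposition}

\begin{proof}
Let $B$ be the completion built in Lemma \ref{lem:key}, and let $L\colon\CC\Gamma\to\E$ be the linear map $g\mapsto u_g$. Suppose that $f$ is supported in the ball of radius $n$. By \eqref{bounds}, $\|\pi(Lf)\|\le Ce^{(2p+1)\phi(n)}\|\,|f|\,\|_{C^*_r\Gamma}$. So, by (RD), $\|Lf\|_B$ is at most a subexponential multiple of $\|f\|_{C^*_r\Gamma}$. For a large enough gauge $\psi$, therefore, both $L\colon A_\psi\to B$ and $A_\psi\to\mathcal B^\infty$ are continuous. By Lemma \ref{lem:weights} we may assume that $q$ is an idempotent matrix over $A_\psi$.

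Put $\theta(a,b)=L(ab)-L(a)L(b)$. On group elements,
\[
\theta(g,g')=([g]\wedge g[g'])\,u_{gg'} .
\]
Suppose $j\ge1$ and $g_0\cdots g_{2j}=e$, and put $\gamma_i=g_0\cdots g_{i-1}$ and $v_i=[\gamma_{i+1}]-[\gamma_i]$. The product $L(g_0)\theta(g_1,g_2)\cdots\theta(g_{2j-1},g_{2j})$ equals $v_1\wedge\dots\wedge v_{2j}$ times factors of the form $1-[\gamma_a]\wedge[\gamma_b]$. Since $[\gamma_{2j+1}]=0$, every $[\gamma_a]$ lies in the span of $v_1,\dots,v_{2j}$. So these factors can be omitted, and the product is $[\gamma_1]\wedge\dots\wedge[\gamma_{2j}]$. It follows that
\begin{equation}\label{fedosov}
\tau\bigl(L(a_0)\theta(a_1,a_2)\cdots\theta(a_{2j-1},a_{2j})\bigr)=
\begin{cases}p!\,t_c(a_0,\dots,a_{2p}),&j=p,\\0,&j\ne p.\end{cases}
\end{equation}
This extends by continuity to matrices over $A_\psi$, and it vanishes when $a_0=1$.

The element $y=L(q)$ satisfies $y-y^2=\theta(q,q)$, whose $(p+1)$-st power is zero. Hence
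\[
y+\bigl(y-\tfrac12\bigr)\sum_{j=1}^p\binom{2j}{j}\theta(q,q)^j
\]
is an idempotent over $B$ which lifts the image of $q$ in $C^*_r\Gamma$. By \eqref{fedosov}, its trace is $\binom{2p}{p}p!\,t_c(q,\dots,q)$.
\end{proof}

\section{The higher Atiyah-Patodi-Singer index formula}\label{sect:theorem}

Assume that we are in one of the cases of Proposition \ref{prop:extension}, and that $D_\pa$ has a gap over $A$. The function
\[
t\mapsto\Tr_\tau\bigl(\D_{B,\pa}\,e^{-t\D_{B,\pa}^2}\bigr)
\]
is $O(t^{1/2})$ at $0$ by Lemma \ref{lem:local}(2). It decays exponentially at infinity by Proposition \ref{prop:gap}(3). Neither fact uses that $N$ bounds.

\begin{definition}
The \emph{higher eta invariant} is the absolutely convergent integral
\begin{equation}\label{eta}
\eta_{(\bc,\Gamma)}(\D_\pa)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\,\Tr_\tau\bigl(\D_{B,\pa}\,e^{-t\D_{B,\pa}^2}\bigr)\,dt .
\end{equation}
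\end{definition}

We can now state and prove the main result.

\begin{theorem}\label{theo:main}
Let $\Gamma$ be a finitely generated group. Let $\widetilde M_0\to M_0$ be a Galois $\Gamma$-covering of a compact oriented even dimensional manifold with boundary, and let $D$ be a Dirac operator on $M_0$, with product structures near the boundary. Assume that $\widetilde D_\pa$ is $L^2$-invertible and that the cocycles in $\bc$ have subexponential growth. Assume also one of the following:
\begin{enumerate}
\item[(I)] $\bc$ is a list of low degree;
\item[(II)] $\bc$ is a cocycle of any positive even degree, and $\Gamma$ has {\rm(SD)};
\item[(III)] $\bc$ is a cocycle of any positive even degree, and the Weitzenb\"ock term of $D_\pa$ is positive.
\end{enumerate}
Put $A=C^*_r\Gamma$ in cases {\rm(I)} and {\rm(II)}, and $A=\ell^1\Gamma$ in case {\rm(III)}. Then the higher index $\Ind_{(\bc,\Gamma)}(\D)=\Phi_\bc(\Ind_A(\D))$ is defined, with a homomorphism $\Phi_\bc\colon K_0(A)\to\CC$ depending only on $\Gamma$ and $\bc$. The integral \eqref{eta} converges absolutely, and
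\begin{equation}\label{main}
\Ind_{(\bc,\Gamma)}(\D)=\int_{M_0}\AS\wedge\omega_\bc-\frac12\,\eta_{(\bc,\Gamma)}(\D_\pa).
\end{equation}
\end{theorem}

\begin{proof}
Proposition \ref{prop:extension} provides $B$, and Proposition \ref{prop:gap} provides the gap over $A$ and over $B$. It remains to prove \eqref{main}.

Insert the remainders \eqref{remainders} into \eqref{calderon}. The last two terms of $S_-$ have trace zero. For the second term of $S_+$ we use \eqref{locality}, the equality $\int\chi_1'\,ds=1$, and the fact that the term $\pa_s$ in \eqref{cylinder} contributes nothing on the diagonal. Writing $\widehat k_T$ for the heat kernel of $\widehat M$, we obtain
\[
\Ind_{(\bc,\Gamma)}(\D)=\int_{\widehat M}\chi_1\str_\tau\widehat k_T(x,x)\,d\mathrm{vol}
-\int_T^\infty\frac{\Tr_\tau\bigl(\D_{B,\pa}e^{-t\D_{B,\pa}^2}\bigr)}{\sqrt{4\pi t}}\,dt+O(T^\infty).
\]
Let $T\downarrow0$. The second integral tends to $\frac12\eta_{(\bc,\Gamma)}(\D_\pa)$. By Lemma \ref{lem:local}(1), the first tends to $\int\chi_1\,\AS\wedge\omega_\bc$. On the end, $\AS\wedge\omega_\bc$ is pulled back from $N$ and so has no part of top degree. This proves \eqref{main}.
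\end{proof}

Under (RD) and polynomial growth, Proposition \ref{prop:compatibility} identifies the left side of \eqref{main} with the higher index of \cite{GMP}. Comparing the two index formulae, written with the same normalisation, we see that on boundaries \eqref{eta} coincides with the higher eta invariant of that paper.

For closed manifolds, case (I) has the following consequence. Let $H^*_{\rm low}(\Gamma)\subset H^*(\Gamma;\CC)$ be the span of the products of classes of degree $1$, $2$ or $3$ in which every factor is represented by a cocycle of subexponential growth and at most one factor has degree $3$.

\begin{corollary}\label{cor:novikov}
Let $\Gamma$ be finitely generated and let $\xi\in H^*_{\rm low}(\Gamma)$.
\begin{enumerate}
\item If $x\in K_*(B\Gamma)$ and $\langle\ch(x),\xi\rangle\ne0$, then the image of $x$ under the reduced assembly map has infinite order in $K_*(C^*_r\Gamma)$.
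\item The higher signatures associated to $\xi$ are oriented homotopy invariants.
\end{enumerate}
In particular, {\rm(2)} holds for every bounded class of degree three of every discrete group.
\end{corollary}

\begin{proof}
(1) We may assume that $\xi$ is a single product. If its degree is odd, replace $\Gamma$, $x$ and $\xi$ by $\Gamma\times\ZZ$, $x\times[S^1]$ and the product of $\xi$ with a generator of $H^1(\ZZ)$. This preserves the hypotheses, and assembly respects external products. So we may assume that $x\in K_0(B\Gamma)$ and that $\xi$ is given by a list $\bc$ of low degree.

Represent $x$ by a twisted spin$^c$ Dirac operator on a closed even dimensional manifold over $B\Gamma$. Its image under assembly is $\Ind_{C^*_r\Gamma}(\D)$. By Theorem \ref{theo:main}, $\Phi_\bc$ takes on this class the value $\int\AS\wedge\omega_\bc$. This is a non-zero multiple of $\langle\ch(x),\xi\rangle$.

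(2) The index class of the signature operator in $K_*(C^*_r\Gamma)$ is an oriented homotopy invariant \cite{KM}. The Chern character of its K-homology class is Poincar\'e dual to the $L$-class, up to a power of $2$ in each degree. Apply (1) to the difference of the signature classes of two homotopy equivalent manifolds.

For the last assertion, note that a map from a closed manifold to $B\Gamma$ factors through the classifying space of a finitely generated subgroup, and that bounded cocycles remain bounded under restriction.
\end{proof}

We end with the limits of Theorem \ref{theo:main}. The main theorem of \cite{OAI} provides a finitely generated group $\Gamma$, a map $T^2\to B\Gamma$ and a class $\xi\in H^2(\Gamma;\ZZ)$ with two properties: $\xi$ evaluates to $1$ on the torus, and the Dirac operator of the torus has index class $0$ in $K_0(C^*_r\Gamma)$. For this class, no homomorphism on $K_0(C^*_r\Gamma)$ can satisfy \eqref{main}. So the growth hypothesis cannot be dropped from (I), even in degree two and for empty boundary. Conversely, Corollary \ref{cor:novikov} shows that this class has no representative of subexponential growth.

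The case left open is that of a general cocycle of subexponential growth and degree at least four, on a group without (SD), with a boundary operator which is only $L^2$-invertible. Our argument stops at \eqref{diagonal}. For such a cocycle $X$ is an infinite dimensional $\ell^1$-space, and the norm of $C^*_r\Gamma$ no longer controls convolution on $X$-valued functions.

\end{document}
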